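\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,slashed}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\sD}{\mathsf D}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ab}{\mathring A}
\newcommand{\ob}{\mathring\omega}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Semiclassical Maxwell equations without cut-off]{Solutions of the semiclassical Maxwell equations without cut-off from a Nash--Moser theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

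\begin{abstract}
We prove local existence and uniqueness for Maxwell's equations sourced by the renormalised current of a quantum Dirac or charged scalar field in four-dimensional Minkowski space. No ultraviolet cut-off, symmetry or smallness is assumed. Admissible initial data exist arbitrarily close to every electromagnetic field. At weak coupling, in spite of the Landau pole, we construct exact solutions on any prescribed compact region which have the renormalised perturbation series as their asymptotic expansion. The proofs rest on tame estimates for the current and on a theorem of Nash--Moser type.
\end{abstract}
\maketitle

\section{Introduction}

In 1934 Dirac observed that the density matrix of the electron sea is singular on the light cone, that the singular part is fixed by the electromagnetic field alone, and that subtracting it leaves a finite current \cite{Dirac}. In the same year Heisenberg studied the coupling of this current to Maxwell's equations \cite{Heisenberg}. Two decades later Landau pointed to a pole in the resummed photon propagator \cite{Landau}, which casts doubt on whether the coupled system makes sense without an ultraviolet cut-off.

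In present-day language the system consists of the \emph{semiclassical Maxwell equations}
\begin{equation}\label{eq:main}
\partial^\nu F_{\nu\mu}=j_\mu+\hbar\,J_\mu(A,\omega),\qquad \sD_A\,\omega^\pm=\omega^\pm\,\sD_A=0 .
\end{equation}
Here $F=dA$ is a classical field and $j$ is a smooth conserved external current, possibly zero. The operator $\sD_A$ is the Dirac or Klein--Gordon operator, $\omega^\pm$ are the two-point functions of a Hadamard state $\omega$, and $J$ is the renormalised current. The constant $\hbar>0$ includes the square of the charge. These equations are the usual description of the backreaction of vacuum polarisation and of pair creation. They have been studied numerically under symmetry assumptions or in lower dimensions, see for instance \cite{Kluger,SWZ}.

The rigorous existence theory in three space dimensions has relied on a cut-off. Hainzl, Lewin and Sparber \cite{HLSp} proved global existence for a Hartree--Fock evolution of the Dirac sea with Coulomb interaction and a momentum cut-off. Stationary solutions were constructed in \cite{HLSe} and, with magnetic fields and Pauli--Villars regulators, in \cite{GHLS}. Gravejat, Lewin and S\'er\'e \cite{GLS} proved that the renormalised series of the electrostatic model is asymptotic to stationary solutions, with a cut-off that must stay below the Landau scale.

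Without cut-off, the Cauchy problem was formulated for a charged scalar field by Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS}. They conjectured that data obeying their \emph{surface Hadamard} condition have a unique development (Conjecture 9 of the arXiv version). The closest theorems we know of concern gravity and its scalar models. Meda, Pinamonti and Siemssen \cite{MPS} solved the semiclassical Einstein equation for homogeneous cosmologies by inverting a retarded logarithmic kernel, and the equations linearised about the vacuum are treated in \cite{MP,GMMPS}. We borrow from these works the inversion of the logarithmic term and the formulation as a forcing problem. To our knowledge, no existence theorem for \eqref{eq:main} in four dimensions without symmetry is available.

There are two obstacles. The first is a \emph{loss of derivatives}: the Hadamard subtraction involves many derivatives of $A$, so that direct estimates of $J$ lose more than the wave equation gains. The second is the Landau pole. The linearised equations have modes growing at a rate $\Lambda\sim e^{c/\hbar}$, so a local existence theorem by itself says nothing about physical time scales.

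Our starting point is the idea by which D'Angelo and Pinamonti \cite{DP} solved a Lorentzian renormalisation group equation. They express a renormalised coincidence limit through M\o ller operators, show with Gr\"onwall's lemma that it is a tame function of the unknown, invert the linearisation, and apply the Nash--Moser theorem. In their problem the unknown is constant in spacetime and the linearisation is parabolic. We carry out the same programme for \eqref{eq:main}, where the unknown is an arbitrary potential and the linearisation is non-local and singular on the whole light cone.

\subsection{A Nash--Moser theorem in paradifferential form}

We need constants that are uniform in several parameters. We therefore replace Hamilton's theorem \cite{Hamilton} by the elementary statement below. Its proof uses smoothing operators and a telescoping sum, a device due to Meyer \cite{Meyer} and H\"ormander \cite{Hormander}; see also \cite{BH}.

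Let $\Xi\ge1$ be a self-adjoint operator on a real Hilbert space. Put $\|u\|_n=\|\Xi^nu\|$, and let $X_\infty$ be the Fr\'echet space on which all these norms are finite.

\begin{theorem}\label{thm:NM}
Let $r\ge2$ be an integer and $\mathcal U=\{u\in X_\infty:\|u\|_r\le1\}$. Let $\Psi:\mathcal U\to X_\infty$ satisfy $\Psi(0)=0$ and, for all integers $n\ge0$,
\begin{equation}\label{eq:NM}
\|\Psi(u)-\Psi(v)\|_n\le\epsilon\|u-v\|_n+\epsilon C_n\big(1+\|u\|_{n+r-1}+\|v\|_{n+r-1}\big)\|u-v\|_0 .
\end{equation}
Suppose that $\epsilon\le\epsilon_0$, $g\in X_\infty$ and $\|g\|_r\le\frac12$. Then the iteration of $u\mapsto\Psi(u)+g$, started at $0$, converges in $X_\infty$ to a fixed point $u$, and $\|u\|_n\le C_n'\|g\|_n$ for $n\ge r$. The constants $\epsilon_0>0$ and $C_n'$ depend only on $r$ and on the sequence $(C_n)$.
\end{theorem}

\begin{proof}
Constants $C_n$ may change from line to line. Let $S_i$ be the spectral projection of $\Xi$ on $[0,2^i)$, so that $S_0=0$. For $u\in\mathcal U$ put $u_i=(S_{i+1}-S_i)u$ and $w_i=\Psi(S_{i+1}u)-\Psi(S_iu)$. Then $\Psi(u)=\sum_iw_i$ in the norm $\|\cdot\|_0$. For $n\ge1$ we have $\|S_{i+1}u\|_{n+r-1}\le2^{(i+1)(n-1)}$, and hence $\|w_i\|_n\le\epsilon(\|u_i\|_n+C_n\|u_i\|_{n-1})$. For $n\ge2$ it follows that
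\[
\|w_i\|_{n\pm1}\le2^{\pm i}d_i,\qquad d_i=2\epsilon\big(\|u_i\|_n+C_n\|u_i\|_{n-1}\big).
\]
Thus $|\langle\Xi^nw_i,\Xi^nw_l\rangle|\le2^{-|i-l|}d_id_l$, and summation gives
\[
\|\Psi(u)\|_n\le4\epsilon\big(\|u\|_n+C_n\|u\|_{n-1}\big).
\]
For small $\epsilon$, the case $n=r$ shows that the iterates satisfy $\|u\|_r\le2\|g\|_r$. Induction on $n$ then bounds them by $C_n'\|g\|_n$ in every higher norm. By \eqref{eq:NM} the map is a contraction for $\|\cdot\|_0$, and interpolation gives convergence in $X_\infty$.
\end{proof}

\subsection{Strategy and summary of results}

We first prove that the regular part of the two-point function is tame, provided that only derivatives \emph{along} the diagonal are counted (Proposition \ref{prop:tame}). We then show that the linearised current equals that of the massless vacuum, up to operators with tame coefficients that lose one time derivative and one logarithm (Proposition \ref{prop:lin}). The retarded inverse of the vacuum operator recovers this loss, and Theorem \ref{thm:NM} applies. At weak coupling we use instead a right inverse which cancels the growing modes by a small change of the field in the past (Proposition \ref{prop:control}).

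The results are Theorems \ref{thm:local}, \ref{thm:data} and \ref{thm:weak}. In short they read as follows.

\begin{theorem}
Consider \eqref{eq:main} for a Dirac or a charged scalar field of mass $m\ge0$.
\begin{enumerate}
\item For every $\hbar>0$, every admissible initial datum has a smooth maximal development, which is unique up to gauge transformations.
\item For every $\hbar>0$, the initial value of any smooth electromagnetic field is a uniform limit of the fields of admissible data.
\item Every smooth solution of the classical Maxwell equations is, on any compact region, the limit as $\hbar\to0$ of exact solutions of \eqref{eq:main}. These have a complete asymptotic expansion in $\hbar$, given by renormalised perturbation theory.
\end{enumerate}
\end{theorem}

Section \ref{sec:eq} defines the current and the Cauchy problem. Section \ref{sec:closed} reduces \eqref{eq:main} to an equation for the potential alone. Statements (1) and (2) are proved in Section \ref{sec:local}, and statement (3) in Section \ref{sec:weak}.

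\section{Semiclassical Maxwell equations}\label{sec:eq}

\subsection{Hadamard states and the renormalised current}

We write $x=(t,\mathbf x)$ and use the signature $(+,-,-,-)$. The closed forward light cone is $\mathcal C$, the open past cone of $x$ is $I^-(x)$, and $\Sigma=\{t=0\}$. Potentials are smooth real one-forms, and
\[
(MA)_\mu=\partial^\nu F_{\nu\mu}=\Box A_\mu-\partial_\mu\,\partial\cdot A,\qquad D_\mu=\partial_\mu+iA_\mu .
\]
The two kinds of matter are treated together by setting
\begin{align*}
\text{scalar:}&\quad \sD=D^\mu D_\mu+m^2, & \sD'&=1, & \Gamma_\mu W(x)&=i(D_\mu-\bar D_\mu)W(x,x),\\
\text{Dirac:}&\quad \sD=m-i\slashed D, & \sD'&=m+i\slashed D, & \Gamma_\mu W(x)&=-\tr\gamma_\mu W(x,x).
\end{align*}
Kernels $W(x,y)$ are composed with differential operators as operators. Thus $D_\mu W$ acts on $x$, while $WD_\mu=-\bar D_\mu W$ with $\bar D_\mu=\partial/\partial y^\mu-iA_\mu(y)$. In both cases
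\[
P:=\sD\sD'=\sD'\sD=D^\mu D_\mu+m^2+\mathsf F,
\]
with $\mathsf F=0$ or $\mathsf F=\frac i2\gamma^\mu\gamma^\nu F_{\mu\nu}$ respectively. Let $S^R,S^A$ be the retarded and advanced propagators of $\sD$. A \emph{state} for $A$ is a pair of distributional kernels with
\[
\sD\omega^\pm=\omega^\pm\sD=0,\qquad\omega^+-\omega^-=-i(S^R-S^A),
\]
which is positive: $\omega^\pm\ge0$ in the scalar case and $\pm\omega^\pm\gamma^0\ge0$ in the Dirac case.

Put $z=x-y$, $q=-z^\mu z_\mu$ and $q_\pm=|\mathbf z|^2-(z^0\mp i0)^2$. For $\ell\ge1$ define
\[
h_0^\pm=\frac1{4\pi^2q_\pm},\qquad h_\ell^\pm=\kappa_\ell\,q^{\ell-1}\log q_\pm,\qquad\kappa_\ell=\frac{(-1)^\ell}{4^{\ell+1}\pi^2\,\ell!\,(\ell-1)!}.
\]
Note that $h^\pm_\ell\in C^{\ell-2}$ for $\ell\ge2$. The Hadamard coefficients are
\begin{equation}\label{eq:V}
\begin{aligned}
V_0(x,y)&=\exp\Big(-i\int_0^1z\cdot A(y+sz)\,ds\Big),\\
V_\ell(x,y)&=-\ell\,V_0(x,y)\int_0^1s^{\ell-1}(V_0^{-1}PV_{\ell-1})(y+sz,y)\,ds .
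\end{aligned}
\end{equation}
They solve $(z\cdot D+\ell)V_\ell=-\ell PV_{\ell-1}$. We set
\[
G_N^\pm=\sum_{\ell=0}^NV_\ell h_\ell^\pm,\qquad W_N^\pm=\omega^\pm-\sD'G_N^\pm .
\]

\begin{definition}
The state is \emph{Hadamard} if, for each $L$, $W_N^\pm\in C^L$ for all large $N$. In that case $(A,\omega)$ is a \emph{Hadamard pair}, and its current is $J(A,\omega)=\Re\Gamma W_N^+$, for any $N\ge5$.
\end{definition}

The vacuum for $A=0$ is Hadamard, and its current vanishes by Lorentz invariance. The derivatives along the diagonal,
\[
T_\mu=\partial/\partial x^\mu+\partial/\partial y^\mu,
\]
annihilate $h_\ell^\pm$. Comparing different values of $N$, we see that a Hadamard pair has $T^\alpha W_N^\pm\in C^{N-2}$ for all $\alpha$. The current is smooth, independent of $N$, gauge invariant and Poincar\'e covariant.

The content of the next two lemmas is known, see \cite{Moretti,Zahn,SZ}. We include proofs in our conventions.

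\begin{lemma}\label{lem:G}
The kernels $PG_N^\pm-(PV_N)h_N^\pm$ and $G_N^\pm P-(V_NP)h_N^\pm$ are linear combinations of $V_\ell$, $DV_\ell$ and $\bar DV_\ell$, $\ell\le N$, with universal coefficients polynomial in $z$. Moreover, $\partial\cdot J=0$.
\end{lemma}

\begin{proof}
We have $\Box h_0=0$ and, for $\ell\ge1$,
\[
\Box h_\ell=h_{\ell-1}+c_\ell q^{\ell-2},\qquad2\partial_\mu h_\ell=z_\mu\big(\ell^{-1}h_{\ell-1}+c_\ell'q^{\ell-2}\big),
\]
with constants such that $c_1=c_1'=0$. Together with the transport equations this gives the claim about $PG_N$.

Let $Q$ be $P$ or, in the Dirac case, $\slashed D$. Put $\delta_PV=z\cdot(D+\bar D)V$ and $\delta_{\slashed D}V=\frac12(\slashed zV-V\slashed z)$. The formal series $\mathsf k=s^{-2}e^{-q/4s}\sum_\ell V_\ell s^\ell/\ell!$ satisfies $(\partial_s+P)\mathsf k=0$, and therefore so does $[Q,\mathsf k]$. Since $\delta_QV_0=0$,
\[
[Q,\mathsf k]=s^{-2}e^{-q/4s}\sum_{\ell\ge0}B_\ell\frac{s^\ell}{\ell!},\qquad B_\ell=[Q,V_\ell]+\frac{\delta_QV_{\ell+1}}{\ell+1}.
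\]
The $B_\ell$ thus solve the transport equations. As $B_0$ vanishes on the diagonal, they all vanish. It follows that
\[
[Q,G_N]=[Q,V_N]h_N+\sum_{\ell=2}^Nc_\ell'q^{\ell-2}\delta_QV_\ell .
\]
For $Q=P$ this gives the claim about $G_NP$.

In the scalar case $\partial\cdot\Gamma W=i[P,W](x,x)=-i[P,G_N](x,x)=0$. In the Dirac case
\[
\partial\cdot\Gamma W=-\tr[\slashed D,W](x,x)=\tr\big(\sD'[\slashed D,G_N]\big)(x,x),
\]
which is a multiple of $\tr(\gamma^\mu\gamma_\mu V_2-\gamma^\mu V_2\gamma_\mu)=0$.
\end{proof}

Given a point $x_0$ and $\lambda>0$, the \emph{rescaled pair} has mass $\lambda m$ and is defined by
\[
A^\lambda(y)=\lambda A(x_0+\lambda y),\qquad\omega^\lambda(y,y')=\lambda^d\omega(x_0+\lambda y,x_0+\lambda y'),
\]
with $d=2$ in the scalar case and $d=3$ in the Dirac case.

\begin{lemma}\label{lem:scaling}
As $\lambda\to0$, the regular part of the rescaled pair satisfies $T^\alpha\partial^\beta W_N^\lambda=O(\lambda^2|\log\lambda|)$ for $|\beta|\le N-2$, locally uniformly in $(x_0,y,y')$. Moreover,
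\begin{equation}\label{eq:anomaly}
J(A^\lambda,\omega^\lambda)(y)=\lambda^3J(A,\omega)(x_0+\lambda y)+b\log\lambda^2\,MA^\lambda(y),
\end{equation}
where $b=1/(48\pi^2)$ in the scalar case and $b=1/(12\pi^2)$ in the Dirac case.
\end{lemma}

\begin{proof}
The rescaled coefficients are $V_\ell^\lambda=\lambda^{2\ell}V_\ell(x_0+\lambda\,\cdot\,,x_0+\lambda\,\cdot\,)$. Hence, with $\sD'$ referring to the rescaled pair,
\[
W_N^\lambda=\lambda^dW_N(x_0+\lambda\,\cdot\,,x_0+\lambda\,\cdot\,)+\log\lambda^2\;\sD'\sum_{\ell=1}^N\kappa_\ell V_\ell^\lambda q^{\ell-1}.
\]
This proves the bound. Only the term $\ell=1$ of the sum contributes to the current. In the radial gauge centred at $y$, formula \eqref{eq:V} gives on the diagonal
\[
V_1=-m^2-\mathsf F,\qquad D_\nu V_1=\tfrac i6(MA)_\nu-\tfrac12\partial_\nu\mathsf F .
\]
So $\Gamma\sD'V_1$ equals $-\frac13MA$ or $-\frac43MA$ respectively, and $\kappa_1=-1/(16\pi^2)$.
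\end{proof}

In particular, a different length scale in the logarithms only shifts $\hbar^{-1}$ by a constant.

\subsection{The Cauchy problem}

An \emph{initial datum} consists of the spatial potential and the electric field on $\Sigma$, together with the Cauchy data of a state. The latter are the restrictions to $\Sigma\times\Sigma$ of $\omega^\pm$ and, in the scalar case, of $D_0\omega^\pm$, $\bar D_0\omega^\pm$ and $D_0\bar D_0\omega^\pm$. Gauge transformations that are trivial on $\Sigma$ preserve the datum.

\begin{definition}\label{def:adm}
A datum is \emph{admissible} if it is induced by a Hadamard pair $(\Ab,\ob)$ on $\R^4$ whose \emph{defect}
\begin{equation}\label{eq:defect}
f=J(\Ab,\ob)+\hbar^{-1}(j-M\Ab)
\end{equation}
vanishes to infinite order on $\Sigma$.
\end{definition}

This is the precise form we give to the surface Hadamard condition of \cite{JKMS}. It asks that \eqref{eq:main} be solvable in formal power series in $t$, and it contains the Gauss law. It is clearly satisfied by any Hadamard pair that solves \eqref{eq:main} near $\Sigma$. The vacuum datum is admissible whenever $j=0$ for $t\le0$. No condition is imposed at spatial infinity.

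A \emph{region} is a relatively open subset $\Omega$ of $\{t\ge0\}$ that contains $\Sigma$, and contains $\overline{I^-(x)}\cap\{t\ge0\}$ for every $x\in\Omega$. A \emph{development} of a datum is a solution $(A,\omega)$ of \eqref{eq:main} on a region which induces the datum. Here $A$ is smooth up to $\Sigma$, and the Hadamard condition is required near each point of the diagonal of $\Omega\times\Omega$, including the boundary points.

\begin{lemma}\label{lem:jets}
Let two pairs $(A,\omega)$ and $(A',\omega')$ on a region be Hadamard in this sense and induce the same datum. If $A_0=A_0'=0$, then $A-A'$ vanishes to infinite order on $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $A-A'=t^n\mathbf a(\mathbf x)+O(t^{n+1})$ with $n\ge1$. We show that $\mathbf a=0$. We restrict all kernels to equal times, so that $\partial_t$ acts as $T_0$.

In the Dirac case let $\varrho=\omega^+\gamma^0$, and let $H$ be the Dirac Hamiltonian. Then
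\[
i\partial_t(\varrho-\varrho')=[H,\varrho-\varrho']+[H-H',\varrho'].
\]
Hence $\varrho-\varrho'=O(t^{n+1})$, and $\partial_t^{n+1}(\varrho-\varrho')$ at $t=0$ is a non-zero multiple of $[\boldsymbol\alpha\cdot\mathbf a,\varrho']$, where $\alpha^i=\gamma^0\gamma^i$. By the Hadamard condition, $\varrho$ and $\varrho'$ both equal $i\slashed\partial h_0\gamma^0$ up to terms which are $O(|\mathbf z|^{-2})$ together with their $t$-derivatives. Therefore
\[
[\boldsymbol\alpha\cdot\mathbf a(\mathbf x),\boldsymbol\alpha\cdot\mathbf z]\,|\mathbf z|^{-4}=O(|\mathbf z|^{-2}),
\]
which forces $\mathbf a=0$.

In the scalar case let $\varrho_{il}$, for $i,l\in\{0,1\}$, be the restriction of $\partial_{x^0}^i\partial_{y^0}^l(\omega^+-\omega'^+)$. These kernels solve a linear system of first order in $t$, with zero data and with sources that are $O(t^n)$. So they are $O(t^{n+1})$, and at $t=0$
\[
\partial_t^{n+1}\varrho_{10}=\partial_t^n\big((P'-P)\omega'^+\big)=c\,\mathbf a\cdot\mathbf z\,|\mathbf z|^{-4}+O(|\mathbf z|^{-2}),\qquad c\neq0 .
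\]
The Hadamard condition makes the left side $O(|\mathbf z|^{-2})$, so again $\mathbf a=0$.
\end{proof}

\section{M\o ller operators and the equation for the potential}\label{sec:closed}

Fix a Hadamard pair $(\Ab,\ob)$, called the \emph{background}. Let $A=\Ab+u$, where $u$ vanishes for $t\le t_0$, and put $\mathsf V=\sD_A-\sD_{\Ab}$. As in \cite{DHP,DP}, we transport the state with the M\o ller operators:
\begin{equation}\label{eq:moller}
\omega_u^\pm=(1-S^R\mathsf V)\,\ob^\pm\,(1-\mathsf VS^A),
\end{equation}
where the propagators are those of $\sD_A$. This is the unique state for $A$ that agrees with $\ob$ when both times are less than $t_0$. The following lemma uses the argument of \cite{FSW}.

\begin{lemma}\label{lem:moller}
The state $\omega_u$ is Hadamard. The current $J[u]:=J(\Ab+u,\omega_u)$ is smooth in any parameters on which $u$ depends smoothly, and its derivative $a\mapsto DJ[u]a(x)$ is a distribution. The map $J$ is \emph{causal}: its values on $I^-(x)$ depend only on the values of $u$ there.
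\end{lemma}

\begin{proof}
The regular part $W=W_N^\pm$ agrees with that of the background in the past, and it solves
\begin{equation}\label{eq:W}
PW=f_1:=-\sD'PG_N^\pm,\qquad WP=f_2:=-\sD'G_N^\pm P .
\end{equation}
By Lemma \ref{lem:G}, $T^\alpha f_1$ and $T^\alpha f_2$ are of class $C^{N-3}$.

Let $\mathbf W=(\partial_x^\alpha\partial_y^\beta W)_{|\alpha|,|\beta|\le1}$. Then \eqref{eq:W} gives one symmetric hyperbolic system in $x$ and one in $y$. Their principal parts are constant, and their zeroth-order coefficients are polynomials in $A$, $\partial A$ and $m^2$. Their sources $\mathbf f_1,\mathbf f_2$ consist of $f_1,f_2$ and their first derivatives.

Let $\mathcal B_t$, $t\ge t_1$, be the time slices of a past cone, with $t_1<t_0$. Write $\tn{\cdot}$ for the supremum over $t,t'$ of the norms of $L^2(\mathcal B_t\times\mathcal B_{t'})$. The energy inequality and Gr\"onwall's lemma, applied first in $y$ and then in $x$, give
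\begin{equation}\label{eq:energy}
\tn{\mathbf W}\le C\big(\|\mathbf W\|_{L^2(\mathcal B_{t_1}\times\mathcal B_{t_1})}+\tn{\mathbf f_1}+\tn{\mathbf f_2}\big).
\end{equation}
The constant depends only on the cone, on $m$, and on the $C^1$ norm of $A$ in the truncated cone.

The regularity theory of these two successive Cauchy problems, with Sobolev's inequality in six variables, gives $T^\alpha W\in C^{N-8}$. It also gives smooth dependence on parameters, and continuity of the variation of $W$ with respect to $a$. Causality follows from finite propagation speed and from the convexity of $I^-(x)$.
\end{proof}

Away from the diagonal, the derivative of $J$ is given by the usual commutator formula. Let $\dot\sD$ be the variation of $\sD$ in the direction $a$. It equals $i(a^\mu D_\mu+D_\mu a^\mu)$ in the scalar case and $\slashed a$ in the Dirac case.

\begin{lemma}\label{lem:kubo}
If $a$ has compact support in $\{t<t(x)\}$, then
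\begin{equation}\label{eq:kubo}
DJ[u]a(x)=-\Re\,i\,\Gamma\big(\omega_u^+\dot\sD\,\omega_u^--\omega_u^-\dot\sD\,\omega_u^+\big)(x).
\end{equation}
The right side may be computed by inserting the Hadamard expansions, with $N$ large, and multiplying functions of $q_+(x-y)$ in the first term and of $q_-(x-y)$ in the second.
\end{lemma}

\begin{proof}
By \eqref{eq:moller}, the variation of $\omega_u^+$ is $-S^R\dot\sD\omega_u^+-\omega_u^+\dot\sD S^A$. Near $(x,x)$ the parametrix does not vary. There we may also replace both $S^R$ and $-S^A$ by $S^R-S^A=i(\omega_u^+-\omega_u^-)$. This gives \eqref{eq:kubo}.

The singular factors in $\omega_u^+(x,y)$ and $\omega_u^-(y,x')$ are functions of $q_+(x-y)$ and $q_+(x'-y)$. They are boundary values, of polynomial growth, from the same half-plane in $y^0$. Their product is therefore the boundary value of the product, and it depends continuously on $(x,x')$ as a distribution of fixed finite order. The second term is treated in the same way.
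\end{proof}

We use the Fourier--Laplace transform $\hat u(k)=\int e^{-\zeta t-i\xi\cdot\mathbf x}u(x)\,dx$, where
\[
k=(\zeta,\xi),\qquad\zeta=\rho+i\tau,\quad\rho>0,\qquad|k|^2=|\zeta|^2+|\xi|^2 .
\]
The symbol of $\Box$ is $p=\zeta^2+|\xi|^2$. The factorisation $p=(\zeta+i|\xi|)(\zeta-i|\xi|)$ shows that
\begin{equation}\label{eq:p}
p\notin(-\infty,0],\qquad\rho|k|\le|p|\le|k|^2 .
\end{equation}

Let $\Phi$ be holomorphic and polynomially bounded on $\{|p|>R\}\setminus(-\infty,0]$, and real on the real axis. By \eqref{eq:p} and Lorentz invariance, $\Phi(p)$ is holomorphic and polynomially bounded in the tube over a translate of the open forward cone. By the Paley--Wiener theorem \cite[Theorem IX.16]{RS}, such a function is the transform of a distribution supported in $\mathcal C$. We denote convolution with this real distribution by $\Phi(\Box)$. These operators are causal. On smooth functions that vanish in the past, they commute with derivatives and multiply like their symbols. In particular, $\Box^{-1}$ is the retarded inverse.

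\begin{lemma}\label{lem:Pi}
Let $\Pi=DJ[0]$ for the background $\Ab=0$, $m=0$, $\ob^\pm=\sD'h_0^\pm$. Then $\Pi=\varpi(\Box)M$, where $\varpi(p)=b\log p+b'$ for some real constant $b'$.
\end{lemma}

\begin{proof}
The operator $\Pi$ is convolution with a Lorentz covariant distribution supported in $\mathcal C$. By \eqref{eq:kubo} this distribution is homogeneous away from the origin, and hence tempered. At $k=(\rho,0)$, rotation invariance and the gauge invariance $\Pi\,d\varphi=0$ force its transform to be a real multiple $\varpi(\rho^2)$ of the symbol of $M$. By \eqref{eq:anomaly}, $\varpi(\lambda^2p)=\varpi(p)+b\log\lambda^2$. Covariance and analyticity extend the identity to all $k$.
\end{proof}

Define the \emph{Landau scale} $\Lambda$ by $b\log\Lambda^2=\hbar^{-1}-b'$, and put
\[
Z(p)=\hbar^{-1}-\varpi(p)=-b\log(p/\Lambda^2),\qquad\cN(u)=J[u]-J[0]-\Pi u .
\]
The map $\cN$ is causal, and $\partial\cdot\cN(u)=0$. Consider the forcing problem
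\begin{equation}\label{eq:forced}
\hbar^{-1}Mu=J[u]-J[0]+f,\qquad\text{that is,}\qquad Z(\Box)Mu=\cN(u)+f ,
\end{equation}
where $f$ is a smooth conserved current. Wherever $f$ equals the defect \eqref{eq:defect}, this is equation \eqref{eq:main} for the pair $(\Ab+u,\omega_u)$.

\section{Existence and uniqueness of local solutions}\label{sec:local}

\subsection{The regular part of the state is tame}

In this subsection and the next, $u$ is supported in a fixed compact set, and $|u|_n$ is its $C^n$ norm.

\begin{definition}
A function $c(u;x,y)$ is \emph{$L$-tame} if there is an integer $r_0$ such that
\[
|T^\alpha\partial^\beta c(u;x,y)|\le C(1+|u|_{n+r_0})\qquad\text{for }|\alpha|\le n,\quad|\beta|\le L .
\]
The constant may depend on $n$, on a bound for $|u|_{r_0}$, and on a bound for $|x|+|y|$.
\end{definition}

Products of $L$-tame functions are $L$-tame. This follows from the Leibniz rule and the interpolation inequality
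\begin{equation}\label{eq:interp}
|u|_{r_0+n}\,|u|_{r_0+n'}\le C\,|u|_{r_0}\,|u|_{r_0+n+n'},
\end{equation}
see \cite[\S II.2.2]{Hamilton}.

A family of backgrounds is \emph{bounded} if the masses are bounded, and if each of the functions $\partial^\alpha\Ab$ and $T^\alpha\partial^\beta W_N^\pm$, $|\beta|\le N-2$, is locally bounded uniformly over the family. All tame estimates below are uniform over bounded families.

\begin{proposition}\label{prop:tame}
The coefficients $V_\ell$ of $\Ab+u$ are $L$-tame for every $L$. If $N\ge L+8$, the regular parts $W_N^\pm$ of $\omega_u$ are $L$-tame, and so are their variations in a fixed direction $a\in C_0^\infty$.
\end{proposition}

\begin{proof}
The derivatives $T$ commute with the substitution $(x,y)\mapsto(y+sz,y)$. The claim for $V_\ell$, and for its variation, therefore follows from \eqref{eq:V} by induction. By Lemma \ref{lem:G}, the sources $\mathbf f_1,\mathbf f_2$ and their variations are $(N-4)$-tame.

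For $l\le L+4$, let $e_{n,l}$ be the maximum of $\tn{T^\alpha\partial^\beta\mathbf W}$ over $|\alpha|\le n$ and $|\beta|\le l$. We commute $T^\alpha\partial^\beta$ with the two hyperbolic systems. Only the zeroth-order coefficients produce commutators, and the data at $t_1$ are those of the background. Hence \eqref{eq:energy} gives, with $r_0$ depending only on $N$,
\[
e_{n,l}\le C(1+|u|_{n+r_0})+C\sum_{\substack{n'\le n,\ l'\le l\\(n',l')\ne(n,l)}}(1+|u|_{n-n'+r_0})\,e_{n',l'} .
\]
Induction and \eqref{eq:interp} yield $e_{n,l}\le C(1+|u|_{n+r_0})$. Sobolev's inequality costs four derivatives and proves the claim for $W$.

The variation $\dot W$ has zero data and solves
\begin{equation}\label{eq:Wdot}
P\dot W=\dot f_1-\dot PW,\qquad\dot WP=\dot f_2-W\dot P .
\end{equation}
In the first-order systems $\dot P$ is a zeroth-order coefficient, so the same argument applies.
\end{proof}

\subsection{The linearised current differs from its vacuum value by tame terms of lower order}

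We call a distribution \emph{subordinate} if it is the kernel of $\partial^\alpha\Box^{-n}\log^l\Box$ with $n\ge1$, where either $|\alpha|\le1$, or else $|\alpha|=2$, $n=1$ and $l\le1$. The kernels of the identity and of $\log\Box$ are linear combinations of subordinate ones.

By \eqref{eq:p} we have $|k|^2\le|p|+2|\zeta|^2\le3|p||\zeta|/\rho$. So every subordinate $K$ satisfies
\begin{equation}\label{eq:sigma}
|\hat K(k)|\le C\sigma(k),\qquad\sigma(k):=\rho^{-1}|\zeta|\log|k|,
\end{equation}
with $C$ independent of $\rho\ge3$.

\begin{proposition}\label{prop:lin}
There are finitely many subordinate distributions $K_i$ such that, for every sufficiently large $L$,
\begin{equation}\label{eq:DN}
D\cN(u)a(x)=\sum_i\int c_i(u;x,y)K_i(x-y)\,a(y)\,dy
\end{equation}
with real matrix-valued $L$-tame coefficients $c_i$.
\end{proposition}

\begin{proof}
We take $N$ much larger than $L$, and first use Lemma \ref{lem:kubo} to compute the kernel for $y\ne x$.

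\emph{Step 1: the kernel off the diagonal.} The function $g=W_N^--W_N^+$ vanishes for $q>0$. The distance from $z$ to the light cone is at most $|q|^{1/2}$. So by Taylor's formula, the tame bound for $T^\alpha\partial^\beta g$ holds with an extra factor $|q|^{(N-8-|\beta|)/2}$. For large $N$, the terms of \eqref{eq:kubo} that contain $g$ are therefore $L$-tame functions supported in $\{z\in\mathcal C\}$. They have the form \eqref{eq:DN}, since the indicator function of $\mathcal C$ is the kernel of $8\pi\Box^{-2}$. We may thus replace $W_N^-$ by $W_N^+$. The two terms of \eqref{eq:kubo} are then the same expression, evaluated at $q_+$ and at $q_-$.

Let $O_i$ denote a sum of monomials $z^\alpha$, $|\alpha|=i$, with tame coefficients. Let $\mathcal L$ denote an expression $O_0+O_0\log q$. Both $DV_0$ and $\bar DV_0$ vanish on the diagonal, so they are $O_1$. In the scalar case we obtain
\begin{align*}
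\omega&=V_0h_0+\mathcal L,\\
D\omega&=V_0\,\partial h_0+O_1q^{-1}+\mathcal L,\qquad\bar D\omega=-V_0\,\partial h_0+O_1q^{-1}+\mathcal L,\\
D\bar D\omega&=-V_0\,\partial\partial h_0+O_2q^{-2}+O_0q^{-1}+\mathcal L .
\end{align*}
The kernel consists of products of two such factors, with two derivatives in total. In the Dirac case
\[
\omega=iV_0\,\slashed\partial h_0+mV_0h_0+O_1q^{-1}+\mathcal L,
\]
and the kernel is built from $\tr\big(\gamma_\mu\omega(x,y)\gamma_\nu\omega(y,x)\big)$. The products of $\slashed\partial h_0$ with $mh_0$ drop out, because the trace of three Dirac matrices vanishes.

Since $V_0(x,y)V_0(y,x)=1$, the product of the leading terms is in both cases exactly the kernel of $\Pi$. Now $\partial h_0=O_1q^{-2}$ and $\partial\partial h_0=O_2q^{-3}+O_0q^{-2}$. Hence all remaining terms are of the types
\begin{equation}\label{eq:types}
\begin{gathered}
O_2\,q^{-3}\log^lq,\qquad O_0\,q^{-2}\log^lq,\qquad O_0\,q^{-1}\log^lq\qquad(l\le1),\\
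O_0\log^lq\qquad(l\le2).
\end{gathered}
\end{equation}

\emph{Step 2: extension to the diagonal.} For $\Re s>0$ we have
\[
i\theta(z^0)(q_+^s-q_-^s)=-2\sin(\pi s)(-q)^s1_{\mathcal C}.
\]
By Riesz's formula \cite{Riesz}, the transform of this function is
\[
4^{s+2}\pi^2\,\frac{\Gamma(s+2)}{\Gamma(-s)}\,p^{-s-2},
\]
where $\Gamma$ is here Euler's function. The family continues meromorphically in $s$ with at most simple poles, and for $z\ne0$ it is entire. Its Laurent coefficients at $s=-n$ thus provide real extensions $K_{n,l}$ of
\[
i\theta(z^0)\big(q_+^{-n}\log^lq_+-q_-^{-n}\log^lq_-\big)
\]
across $z=0$. The transform of $K_{n,l}$ is $p^{n-2}$ times a polynomial in $\log p$ of degree at most $l+1$.

Multiplication by $z$ differentiates the transform. So for $l\le1$, the kernel $z_\mu z_\nu K_{3,l}$ is a combination of the kernels of $\partial_\mu\partial_\nu\Box^{-1}\log^i\Box$ with $i\le1$, and of $\log^i\Box$ with $i\le2$. Consequently, all the terms \eqref{eq:types} extend to tame multiples of subordinate kernels and of the kernel $K_*$ of $\log^2\Box$. Since $z_\mu K_*$ is a multiple of a subordinate kernel, we may freeze the coefficient of $K_*$ at $y=x$.

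For fixed $x$, what is left is a distribution supported at $y=x$. Thus
\begin{equation}\label{eq:DN2}
D\cN(u)a(x)=\sum_i\int c_iK_i\,a\,dy+c_*(x)(\log^2\Box)\,a(x)+\sum_\alpha l_\alpha(x)\partial^\alpha a(x),
\end{equation}
where the last sum is finite.

\emph{Step 3: the local terms.} Fix $u$, $x$ and a test form $a$, and put $a_\lambda(y)=a((y-x)/\lambda)$. We claim that
\begin{equation}\label{eq:claim}
D\cN(u)a_\lambda(x)=O(|\log\lambda|)\qquad\text{as }\lambda\to0 .
\end{equation}
By gauge invariance we may assume that $A=\Ab+u$ vanishes at $x$. Let $J^\lambda$ be the current map whose background is the pair $(A,\omega_u)$ rescaled about $x$. The last term of \eqref{eq:anomaly} is linear in the potential and is the same for every background. It therefore cancels in $DJ-\Pi$, and
\[
D\cN(u)a_\lambda(x)=\lambda^{-2}\big(DJ^\lambda[0]-\Pi\big)a(0).
\]
We have $A^\lambda=O(\lambda^2)$ in $C^\infty$, and the squared mass is $\lambda^2m^2$. By Lemma \ref{lem:scaling}, $W^\lambda=O(\lambda^2|\log\lambda|)$. For the massless vacuum all three quantities vanish.

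In the scalar case, the problems \eqref{eq:Wdot} for these two backgrounds thus have coefficients and sources that differ by $O(\lambda^2|\log\lambda|)$. By \eqref{eq:energy}, applied also to derivatives, their solutions differ by the same amount in $C^1$. This proves \eqref{eq:claim}.

In the Dirac case $\sD'$ contains the first power of the mass. However, $P$, $\dot P$ and $G_N$ commute with $\gamma^5$, and the current only involves the part of $W$ that anticommutes with $\gamma^5$. This part solves \eqref{eq:W} and \eqref{eq:Wdot} with $i\slashed D$ in place of $\sD'$. The same argument then proves \eqref{eq:claim}.

Now insert $a_\lambda$ in \eqref{eq:DN2}. By scaling, the subordinate terms are $O(|\log\lambda|)$, and we find
\[
(\log\lambda^2)^2c_*(x)a(0)+\sum_\alpha\lambda^{-|\alpha|}l_\alpha(x)\partial^\alpha a(0)=O(|\log\lambda|).
\]
Since $a$ is arbitrary, $c_*=0$, and $l_\alpha=0$ for $\alpha\ne0$.

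Finally, apply \eqref{eq:DN2} to fixed test forms that are constant near a given compact set. The left side is tame by Proposition \ref{prop:tame}. So are the integrals, because after the substitution $y=x-z$ the derivatives in $x$ act on $c_i$ as $T$. Hence $l_0$ is tame, and \eqref{eq:DN} follows.
\end{proof}

We now choose the spaces. Fix $\chi\in C_0^\infty(\R^4)$, and let $t_\chi$ be the maximum of $t$ on its support. For $\rho\ge4$ and real one-forms $u$, put
\[
\|u\|_n^2=e^{2\rho t_\chi}\int|k|^{2n}|\hat u(k)|^2\,d\tau\,d\xi .
\]
These norms define a space $X_\infty$ as in Theorem \ref{thm:NM}. We have $|\chi u|_n\le C_n\|u\|_{n+3}$ with $C_n$ independent of $\rho$. We regard $\sigma^{-1}$ as a multiplier on $X_\infty$.

\begin{proposition}\label{prop:fixed}
Fix $\chi$, a bounded family of backgrounds, and constants $B_n\ge0$. There are $r\ge4$ and $\epsilon_1>0$ with the following property. Let $E$ be a linear operator on $X_\infty$ such that, for some $\epsilon\le\epsilon_1$ and all $n\ge0$,
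\begin{equation}\label{eq:E}
\|Eg\|_n\le\epsilon\big(\|\sigma^{-1}g\|_n+B_n\|\sigma^{-1}g\|_0\big).
\end{equation}
If $f$ is smooth and $\|E\chi f\|_r\le\frac12$, then
\begin{equation}\label{eq:fixed}
u=E\chi\big(\cN(\chi u)+f\big)
\end{equation}
has a solution, obtained by iteration from $0$, with $\|u\|_n\le C_n\|E\chi f\|_n$ for $n\ge r$. The numbers $r$, $\epsilon_1$ and $C_n$ do not depend on $\rho$ or $E$.
\end{proposition}

\begin{proof}
Consider one term $cK$ of \eqref{eq:DN}. Let $\tilde c(\eta,\eta')$ be the Fourier transform of $\chi(x)c(u;x,x-z)\chi(x-z)$ with respect to $(x,z)$. By tameness,
\[
|\tilde c(\eta,\eta')|\le C_n(1+|u|_{n+7+r_0})\langle\eta\rangle^{-n-7}\langle\eta'\rangle^{-7}.
\]
Up to a constant factor, the contribution of this term to the transform of $\chi D\cN(u)\chi a$ is
\[
\iint\tilde c(\eta,\eta')\,\hat K(k-\eta-\eta')\,\hat a(k-\eta)\,d\eta\,d\eta',
\]
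where the shifts act on $(\tau,\xi)$. We use \eqref{eq:sigma} together with
\begin{equation}\label{eq:temperate}
\sigma(k-\eta)\le C\langle\eta\rangle^2\sigma(k),\qquad|k|^n\le2|k-\eta|^n+C_n|\eta|^n .
\end{equation}
Young's inequality gives
\begin{equation}\label{eq:DNest}
\|\sigma^{-1}\chi D\cN(u)\chi a\|_n\le C\|a\|_n+C_n(1+|u|_{n+7+r_0})\|a\|_0 .
\end{equation}
The constants depend on a bound for $|u|_{7+r_0}$ but not on $\rho$, and $C$ does not depend on $n$.

Put $r=r_0+11$. Integrating \eqref{eq:DNest} along a segment and using \eqref{eq:E}, we obtain \eqref{eq:NM} for $\Psi(u)=E\chi\cN(\chi u)$, with $C\epsilon$ in place of $\epsilon$. Theorem \ref{thm:NM} concludes the proof.
\end{proof}

\subsection{The vacuum operator is invertible, and its inverse recovers the loss}

Let $E_0=(\Box Z(\Box))^{-1}$ be the retarded inverse. If $\rho\ge\max(4,\Lambda^2)$, then $|p|/\Lambda^2\ge|k|$ by \eqref{eq:p}, and
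\begin{equation}\label{eq:ret}
|pZ(p)|\ge b\,\rho|k|\log|k|\ge b\rho^2\sigma(k).
\end{equation}
Thus $E_0$ satisfies \eqref{eq:E} with $\epsilon=(b\rho^2)^{-1}$ and $B_n=0$.

Let $\mathcal O$ be an open set that contains the closed past cone of each of its points. A \emph{retarded solution} on $\mathcal O$ is a smooth solution of \eqref{eq:forced} there which vanishes for $t\le t_0$, for some $t_0$, and satisfies $\partial\cdot u=0$.

\begin{proposition}\label{prop:unique}
There is at most one retarded solution on $\mathcal O$.
\end{proposition}

\begin{proof}
Let $u,v$ be two such solutions. Since $Mu=\Box u$, we have $u=E_0(\cN(u)+f)$, and likewise for $v$. Given $x_*\in\mathcal O$, choose $\chi\in C_0^\infty(\mathcal O)$ equal to $1$ on $\overline{I^-(x_*)}\cap\{t\ge t_0\}$. On $I^-(x_*)$, the form $w=\chi(u-v)$ satisfies $w=\mathcal Tw$, where
\[
\mathcal T=E_0\,\chi\int_0^1D\cN(\chi v+sw)\,ds\;\chi .
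\]
By \eqref{eq:DNest} and \eqref{eq:ret}, the norm of $\mathcal T$ for $\|\cdot\|_0$ is at most $\frac12$ when $\rho$ is large. Let $\mathbf 1$ be the indicator function of $I^-(x_*)$. Causality gives $\mathbf 1w=\mathbf 1\mathcal T\mathbf 1w$, and hence $\mathbf 1w=0$.
\end{proof}

We say that $\chi$ is \emph{adapted} to $x_*$ if $\chi=1$ on $\overline{I^-(x_*)}\cap\{t\ge-1\}$.

\begin{proposition}\label{prop:ret}
Fix a background, $\hbar>0$, a point $x_*$ with an adapted $\chi$, and a compact set $B\subset\Sigma$. There are $\delta,C>0$ such that the following holds for all $x_0\in B$ and $0<\lambda\le1$. Let $f$ be conserved, and put $f^\lambda(y)=\lambda^3f(x_0+\lambda y)$. Suppose that $f^\lambda$ vanishes at the points of $I^-(x_*)\cup\supp\chi$ with $t\le-1$, and that $|\chi f^\lambda|_r\le\delta$. Then there is a retarded solution on $I^-(x_0+\lambda x_*)$. It vanishes for $t\le-\lambda$ and satisfies
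\begin{equation}\label{eq:small}
\lambda|u|+\lambda^2|\partial u|\le\frac{C\,|\chi f^\lambda|_r}{1+|\log\lambda|}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:anomaly}, the equation for $u^\lambda(y)=\lambda u(x_0+\lambda y)$ is \eqref{eq:forced} with the rescaled background, the source $f^\lambda$, and the Landau scale $\lambda\Lambda$. By Lemma \ref{lem:scaling}, the rescaled backgrounds form a bounded family.

Fix $\rho\ge\max(4,\Lambda^2)$ with $(b\rho^2)^{-1}\le\epsilon_1$. The rescaled symbol satisfies $|Z|\ge b(\log|k|+2|\log\lambda|)$. So \eqref{eq:ret} still holds, and $\|E_0\chi f^\lambda\|_r$ is bounded by the right side of \eqref{eq:small}. For small $\delta$, Proposition \ref{prop:fixed} gives a solution $u^\lambda$ of \eqref{eq:fixed}, together with the bound \eqref{eq:small}.

By causality all iterates vanish for $t\le-1$. On $I^-(x_*)$ the cut-offs can therefore be dropped, and $u^\lambda=E_0(\cN(u^\lambda)+f^\lambda)$ there. The source is conserved, so $\partial\cdot u^\lambda=0$ on $I^-(x_*)$, and \eqref{eq:forced} follows.
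\end{proof}

\begin{theorem}\label{thm:local}
Let $m\ge0$ and $\hbar>0$. Every admissible datum has a development. Any two developments agree on the intersection of their regions, up to a gauge transformation that is trivial on $\Sigma$. There is a maximal development, which up to gauge extends all others.
\end{theorem}

\begin{proof}
Take as background the pair of Definition \ref{def:adm}, in the gauge $\Ab_0=0$. Let $f$ be its defect for $t\ge0$, extended by zero. It is smooth and conserved.

Let $x_*=(1,\mathbf 0)$ and $x_0\in\Sigma$. Since $|\chi f^\lambda|_r=O(\lambda^3)$, Proposition \ref{prop:ret} applies for small $\lambda$. By Proposition \ref{prop:unique}, the solutions obtained for different $x_0$ agree on overlaps and vanish for $t\le0$. They define a retarded solution $u$ near $\{t\le0\}$, and $(\Ab+u,\omega_u)$ is a development.

Conversely, let $(A,\omega)$ be a development on $\Omega$. By integrating in $t$ we reach the gauge $A_0=0$. By Lemma \ref{lem:jets}, $u=A-\Ab$ extends by zero to a smooth form on $\mathcal O=\Omega\cup\{t<0\}$. Uniqueness for the linear Cauchy problem gives $\omega=\omega_u$ on $\Omega\times\Omega$. The gauge function $-\Box^{-1}\partial\cdot u$ vanishes for $t\le0$ and turns $u$ into a retarded solution. Proposition \ref{prop:unique} now gives uniqueness. The union of all these retarded solutions is the maximal development.
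\end{proof}

\subsection{Admissible data are dense}

Admissibility consists of infinitely many conditions. We now show that they can be met near any Hadamard pair, by modifying the potential in a thin layer below $\Sigma$.

Every smooth conserved current can be written as $f=(-\operatorname{div}\mathbf Y,\partial_t\mathbf Y)$. To see this, solve $\operatorname{div}\mathbf Y=-f^0$ on $\Sigma$ and integrate in $t$. For a smooth function $\vartheta$, the current
\begin{equation}\label{eq:cut}
f_\vartheta=\big(-\operatorname{div}(\vartheta\mathbf Y),\,\partial_t(\vartheta\mathbf Y)\big)
\end{equation}
is conserved. It equals $f$ on open sets where $\vartheta=1$, and it vanishes on open sets where $\vartheta=0$.

\begin{theorem}\label{thm:data}
Let $(\Ab,\ob)$ be any Hadamard pair, let $\hbar>0$, and let $\varepsilon$ be a positive continuous function on $\R^3$. There is a smooth $u$ such that
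\[
u=0\quad\text{for }t\le-\min(1,\varepsilon(\mathbf x)),\qquad|u|+|\partial u|\le\varepsilon(\mathbf x)\quad\text{for }t\le0,
\]
and such that $(\Ab+u,\omega_u)$ induces an admissible datum.
\end{theorem}

\begin{proof}
Let $x_*=(1,\mathbf 0)$, and let $\chi$ be adapted to it. Let $\lambda(\mathbf x)\in(0,1]$ be smooth, with derivatives of orders $1,\dots,r+1$ bounded by a small constant $c$ that depends only on $\chi$. Such a function can be chosen below any given positive continuous function, by adding the elements of a partition of unity with small positive weights.

Let $f$ be the defect \eqref{eq:defect}. Put $\vartheta=\vartheta_0(t/\lambda(\mathbf x))$, where $\vartheta_0$ is smooth, equal to $0$ on $(-\infty,-\frac12]$ and equal to $1$ on $[-\frac14,\infty)$.

Rescale about $x_0=(0,\mathbf x_0)$ by the factor $\lambda_0=\lambda(\mathbf x_0)$. The function $\lambda(\mathbf x_0+\lambda_0\mathbf y)/\lambda_0$ differs from $1$ by at most $c|\mathbf y|$, and its derivatives of orders $1,\dots,r+1$ are at most $c$. So for small $c$, the current $f_\vartheta$ satisfies the support condition of Proposition \ref{prop:ret}. By \eqref{eq:cut}, moreover, $|\chi f_\vartheta^{\lambda_0}|_r\le C\lambda_0^2$. The constant is locally bounded in $\mathbf x_0$ and does not depend on the choice of the function $\lambda$.

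For sufficiently small $\lambda$ we thus obtain a retarded solution with source $f_\vartheta$ on each cone $I^-(x_0+\lambda_0x_*)$. It vanishes for $t\le-\lambda_0$, and by \eqref{eq:small} it obeys $|u|+|\partial u|\le C/(1+|\log\lambda_0|)$. By Proposition \ref{prop:unique}, these solutions patch together on a neighbourhood of $\{t\le0\}$. We extend the result to $\R^4$ with a cut-off equal to $1$ near $\{t\le0\}$. Since $f_\vartheta=f$ near $\Sigma$, equation \eqref{eq:main} holds just below $\Sigma$, and hence to infinite order on $\Sigma$.
\end{proof}

\begin{remark}
Every potential agrees near $\Sigma$ with that of a Hadamard pair: cut it off in the past and apply Lemma \ref{lem:moller} to the vacuum. So every smooth initial electromagnetic field is a uniform limit of admissible ones. The original pair need not obey the Gauss law, because the polarisation created in the layer supplies the missing charge.
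\end{remark}

\section{Solutions at weak coupling}\label{sec:weak}

As $\hbar\to0$, the retarded inverse requires an exponentially large $\rho$. Indeed, for $|\xi|<\Lambda$ the symbol $Z(p)$ has a simple zero at
\[
\zeta=\nu(\xi):=(\Lambda^2-|\xi|^2)^{1/2}.
\]
There are no other zeros with $\Re\zeta>0$. We first construct a right inverse that works for $\rho$ of order $\log\Lambda$, and so costs only a power of $\Lambda$. We then construct an approximate solution whose error is $O(\Lambda^{-\infty})$, that is, $O(e^{-C/\hbar})$ for every $C$. Throughout this section $\hbar$ is small.

\subsection{The growing modes can be cancelled from the past}

The next construction is reminiscent of the pre-acceleration by which Dirac removed the runaway motions of a classical electron \cite{Dirac38}.

\begin{proposition}\label{prop:control}
Fix $t_*>0$. For each $\rho\ge4$ there is a linear operator $E_1$ on $X_\infty$ such that $E_1g=0$ for $t\le-1$, and
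\[
Z(\Box)E_1g=\Box^{-1}g\qquad\text{for }-\tfrac14\le t\le t_* .
\]
It satisfies \eqref{eq:E} with $\epsilon=C\rho^{-1}\log\Lambda$, where $C$ and $B_n$ are independent of $\rho$ and $\Lambda$.
\end{proposition}

\begin{proof}
Choose $\chi_1,\chi_2,\phi\in C_0^\infty(\R)$ as follows. The function $\chi_1$ is supported in $(-\frac12,\infty)$ and equals $1$ on $[-\frac14,t_*]$. The function $\chi_2$ equals $1$ on $[-1,t_*]$. The function $\phi\ge0$ is supported in $(-1,-\frac34)$ and has integral $1$.

Call $\xi$ \emph{unstable} if $|\xi|<\Lambda$ and $\nu(\xi)>\rho$. Put $w=\chi_1(t)\Box^{-1}g$. After a Fourier transform in space, define
\[
w'(t,\xi)=w(t,\xi)-\beta(\xi)e^{\rho t}\phi(t),\qquad\beta(\xi)=\frac{\int e^{-\nu t}w(t,\xi)\,dt}{\int e^{(\rho-\nu)t}\phi(t)\,dt}
\]
for unstable $\xi$, and $w'=w$ for all other $\xi$. We set
\[
E_1g=\chi_2(t)\,Z(\Box)^{-1}w',
\]
with the retarded inverse of $Z(\Box)$. This operator preserves real forms. The support property and the equation follow from causality.

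For the estimate, put $\rho'=\rho-1$ if $\xi$ is unstable, and $\rho'=\rho+1$ otherwise. By construction $\hat w'(\nu,\xi)=0$ for unstable $\xi$. In both cases $\hat w'/Z$ is therefore holomorphic for $\Re\zeta\ge\rho'$, and $Z(\Box)^{-1}w'$ can be computed on the line $\Re\zeta=\rho'$. We claim that on this line
\begin{equation}\label{eq:ghost}
|pZ(p)|\ge c\,\frac{|\zeta|\log|k|}{\log\Lambda}.
\end{equation}

Suppose first that $|p-\Lambda^2|\ge\Lambda^2/2$. Then $|Z|\ge c$, and also $|Z|\ge b(\log|k|-2\log\Lambda)$. Hence $|Z|\ge c\log|k|/\log\Lambda$, and \eqref{eq:ghost} follows from $|p|\ge|\zeta|$.

Otherwise we have $|pZ|\ge c|p-\Lambda^2|$ and $\log|k|\le\log|p|\le3\log\Lambda$. It remains to see that $|p-\Lambda^2|\ge|\zeta|$. For $|\xi|\ge\Lambda$ this follows from \eqref{eq:p}, with $|\xi|^2-\Lambda^2$ in place of $|\xi|^2$. For $|\xi|<\Lambda$ it follows from $p-\Lambda^2=(\zeta-\nu)(\zeta+\nu)$ and $|\rho'-\nu|\ge1$. This proves \eqref{eq:ghost}.

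At fixed $\xi$, multiplication by $\chi_1$ or $\chi_2$ maps transforms on either of the lines $\Re\zeta=\rho,\rho'$ to transforms on the other. Its kernel is $O(\langle\tau-\tau'\rangle^{-l})$ for every $l$, uniformly in $\xi$, $\rho$ and $\Lambda$.

The correction term has a kernel with the same bound. Indeed, the denominator of $\beta$ is at least $e^{3(\nu-\rho)/4}$, and the functions $\chi_1(t)e^{-(\nu-\rho)(t+3/4)}$ form a bounded set in $C_0^\infty$. Hence
\[
|\beta(\xi)|\le C_l\int\langle\tau'\rangle^{-l}\,|p^{-1}\hat g|(\rho+i\tau',\xi)\,d\tau',
\]
while the transform of $e^{\rho t}\phi$ on the line $\Re\zeta=\rho'$ is $O(\langle\tau\rangle^{-l})$.

Finally, the values of $\sigma/|p|$ at $\rho+i\tau'$ and at $\rho'+i\tau$ differ by a factor of at most $C\langle\tau-\tau'\rangle^4$, because $|p|\ge|k|$. Combining these facts with \eqref{eq:ghost}, we get
\[
|\widehat{E_1g}|(\rho+i\tau,\xi)\le C_l\frac{\log\Lambda}\rho\int\langle\tau-\tau'\rangle^{-l}\,|\sigma^{-1}\hat g|(\rho+i\tau',\xi)\,d\tau' .
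\]
Now \eqref{eq:E} follows from \eqref{eq:temperate} and Young's inequality.
\end{proof}

\subsection{The perturbation series is asymptotic to exact solutions}

Fix a background and a smooth conserved current $f$ that vanishes for $t\le0$, both independent of $\hbar$. The \emph{renormalised perturbation series} is the unique formal solution $\sum_{n\ge1}\hbar^nu_n$, vanishing for $t\le0$, of
\begin{equation}\label{eq:series}
u=\hbar\,\Box^{-1}\big(J[u]-J[0]+f\big).
\end{equation}
Its coefficients are well defined and smooth by Lemma \ref{lem:moller}.

\begin{proposition}\label{prop:approx}
Fix a point $x_*$. For small $\hbar$ there are smooth forms $u^\hbar$, supported in a fixed compact subset of $\{t\ge0\}$, with $u^\hbar=O(\hbar)$ in $C^\infty(\R^4)$. In $C^\infty(I^-(x_*))$ they satisfy $u^\hbar\sim\sum_n\hbar^nu_n$ and
\[
f^\hbar:=J[u^\hbar]-J[0]+f-\hbar^{-1}Mu^\hbar=O(\Lambda^{-\infty}).
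\]
\end{proposition}

\begin{proof}
We damp high frequencies with the causal multiplier
\[
\psi(p)=1-\exp\big(-(\Lambda^{1/2}/p)^{1/4}\big).
\]
On the cut plane it satisfies
\[
|\psi|\le\min\big(2,|\Lambda^{1/2}/p|^{1/4}\big),\qquad|1-\psi|\le C_n\,|p|^n\Lambda^{-n/2}\quad\text{for all }n .
\]
For $|p|\ge1$ this gives $|\psi\log p|\le\log\Lambda+C$. Since $\hbar^{-1}=2b\log\Lambda+b'$, we have $\hbar|\psi\varpi|\le\frac23$ for small $\hbar$. Hence
\[
E_2(p)=\frac{\hbar\psi}{p\,(1-\hbar\psi\varpi)}
\]
defines a causal operator. By \eqref{eq:p},
\[
|E_2|\le6\hbar,\qquad\sigma|E_2|\le3\hbar\rho^{-2}|\psi\log p|\le C\rho^{-2}.
\]

Let $\chi$ be adapted to $x_*$, and fix a large $\rho$ independent of $\hbar$. Proposition \ref{prop:fixed} gives a solution of
\[
u=E_2\,g,\qquad g=\chi\big(\cN(\chi u)+f\big),
\]
with $u=O(\hbar)$ in $X_\infty$. As in the proof of Proposition \ref{prop:ret}, $u$ vanishes for $t\le0$, and $\partial\cdot u=0$ on $I^-(x_*)$. Put $u^\hbar=\chi u$.

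The equation for $u$ says that $\hbar^{-1}\Box u=\psi(\Box)g'$, where $g'=\varpi(\Box)\Box u+g$ is bounded in $X_\infty$. On $I^-(x_*)$ we have $\Box u=Mu^\hbar$ and $g'=J[u^\hbar]-J[0]+f$. So on this cone
\[
f^\hbar=(1-\psi(\Box))g'=O(\Lambda^{-\infty}).
\]

In particular, $u^\hbar$ solves \eqref{eq:series} on $I^-(x_*)$ up to $O(\Lambda^{-\infty})$. Let $s_n$ be the partial sum of the series up to order $n$, with $s_0=0$. By Taylor's formula,
\[
u^\hbar-s_n=\hbar\,\Box^{-1}\big(J[u^\hbar]-J[s_{n-1}]\big)+O(\hbar^{n+1}).
\]
If $u^\hbar-s_{n-1}=O(\hbar^n)$ in $C^\infty(I^-(x_*))$, then so is the difference of the currents, by Proposition \ref{prop:lin} and causality. The expansion follows by induction.
\end{proof}

\begin{theorem}\label{thm:weak}
Let $(\Ab,\ob)$ be a Hadamard pair with $M\Ab=j$, and let $\mathcal R\subset\R^4$ be compact. For all sufficiently small $\hbar$ there is a Hadamard pair $(A_\hbar,\omega_\hbar)$ that solves \eqref{eq:main} exactly on a neighbourhood of $\mathcal R$. The difference $A_\hbar-\Ab$ has compact support, the state $\omega_\hbar$ is given by \eqref{eq:moller}, and
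\[
A_\hbar\sim\Ab+\sum_{n\ge1}\hbar^nu_n\qquad\text{in }C^\infty(\mathcal R).
\]
The series is the renormalised perturbation series for the source $J(\Ab,\ob)$, switched on before $\mathcal R$ as in \eqref{eq:cut}.

Suppose in addition that $J(\Ab,\ob)=0$ for $t\le0$ and that $\mathcal R\subset\{t\ge0\}$. Then no switching is needed. Moreover, $A_\hbar=\Ab$ for $t\le-1$, and for $t\le0$ all derivatives of $A_\hbar-\Ab$ are $O(e^{-C/\hbar})$ for every $C$.
\end{theorem}

\begin{proof}
The defect of the background is $J(\Ab,\ob)$. In the special case let $f$ be this current. In general, translate time so that $\mathcal R\subset\{t>1\}$, and let $f$ be the cut-off current \eqref{eq:cut}, with $\vartheta=0$ for $t\le0$ and $\vartheta=1$ for $t\ge1$.

Choose $x_*$ with $\mathcal R\subset I^-(x_*)$, and let $\chi$ be adapted to it. Apply Proposition \ref{prop:approx} to a larger cone containing $\supp\chi$. By Proposition \ref{prop:tame}, the pairs $(\Ab+u^\hbar,\omega_{u^\hbar})$ form a bounded family. We take them as new backgrounds, and let $\cN$ refer to them. The current $f^\hbar$ is conserved and vanishes for $t\le0$. It remains to solve
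\begin{equation}\label{eq:last}
Z(\Box)Mv=\cN(v)+f^\hbar\qquad\text{near }\mathcal R .
\end{equation}

Let $E_1$ be given by Proposition \ref{prop:control} with $t_*=t(x_*)$. Take $\rho=C_*\log\Lambda$, with $C_*$ independent of $\hbar$ and so large that $\epsilon\le\epsilon_1$. Then
\[
\|E_1\chi f^\hbar\|_n\le C_n\,\rho^ne^{\rho t_\chi}|\chi f^\hbar|_n=O(\Lambda^{-\infty}),
\]
because $e^{\rho t_\chi}$ is a fixed power of $\Lambda$. Proposition \ref{prop:fixed} gives a solution of
\[
v=E_1g,\qquad g=\chi\big(\cN(\chi v)+f^\hbar\big),
\]
with $|\chi v|_n=O(\Lambda^{-\infty})$ for all $n$.

Since $v=0$ for $t\le-1$, on $I^-(x_*)$ we have $\chi v=v$ and $g=\cN(v)+f^\hbar$. In particular $g$ is conserved there. On $I^-(x_*)\cap\{t>-\frac14\}$ it follows that
\[
Z(\Box)Mv=M\Box^{-1}g=g-d\,\Box^{-1}\partial\cdot g=g,
\]
which is \eqref{eq:last}. The potential $A_\hbar=\Ab+u^\hbar+\chi v$ has all the stated properties.
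\end{proof}

\begin{remark}
The proof uses the equation $M\Ab=j$ only near $\mathcal R$. By the remark after Theorem \ref{thm:data}, it therefore applies to every smooth classical solution. The special case covers an arbitrarily strong external current that is switched on after $t=0$ and acts on the vacuum. The series is then that of ordinary retarded perturbation theory, and the Landau instability is avoided on $\mathcal R$ by a preparation that is smaller than every power of $\hbar$. This is a dynamical counterpart, without cut-off, of the main theorem of \cite{GLS}.
\end{remark}

\begin{remark}
The solutions of Theorem \ref{thm:weak} are of the kind that \cite{PS,JKMS} propose to regard as physical. We have proved an expansion to all orders at $\hbar=0$, but not the joint smoothness in $\hbar$ that is required in \cite{JKMS}. We do not claim that these solutions are stable, or that the maximal developments of Theorem \ref{thm:local} are global.
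\end{remark}

\end{document}
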